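\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{prob}[thm]{Problem}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}
\def\H{\mathcal H}
\def\K{\mathcal K}
\def\E{\mathcal E}
\def\F{\mathcal F}
\def\G{\mathcal G}
\def\L{\mathcal L}
\def\M{\mathcal M}
\def\p{\partial}
\def\eps{\varepsilon}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\dv}{div}

\begin{document}
\title{K-energy, heat kernels, and uniqueness of singular limits of K\"ahler metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that in any K\"ahler class whose K-energy is bounded below, minimizing sequences have at most one non-collapsed limit, up to closed sets of measure zero. No condition is imposed on the singularities of the limit. It may be incomplete, noncompact or disconnected, and the rest of the manifold may collapse. This extends the theorem of Chen and Sun on compact smooth cscK limits in integral classes, and applies to the Calabi flow and to Chen's continuity path. The proof rests on a stability inequality: after a twisted K\"ahler--Einstein regularization, any two almost minimizers have almost the same heat kernel, up to a symplectomorphism.
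\end{abstract}

\tableofcontents

\section{Introduction}

Let a compact group $G$ act on a polarized manifold. An orbit of $G^{\mathbb C}$ is semistable exactly when its Kempf--Ness function is bounded below. Minimizing sequences then approach the zeros of the moment map in the orbit closure, and these zeros form a single $G$-orbit.

Fujiki \cite{Fu} and Donaldson \cite{D1} showed that the search for constant scalar curvature K\"ahler (cscK) metrics has the same formal structure, with the K-energy $\M$ as Kempf--Ness function. Uniqueness inside an orbit is the uniqueness of cscK metrics in a K\"ahler class \cite{D2,CT,BB}. For the orbit closure, fix a compact connected K\"ahler manifold $(X,J)$ of dimension $n$ and a K\"ahler class $\alpha$. A compact K\"ahler manifold is \emph{adjacent} to $\alpha$ if it is a $C^\infty$ limit of pullbacks of $(J,\omega_i)$ by diffeomorphisms, with $\omega_i\in\alpha$.

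\begin{thm}[Chen--Sun \cite{CS}]
If $\alpha$ is integral, any two cscK manifolds adjacent to $\alpha$ are isomorphic.
\end{thm}

In \cite[\S9]{CS} the authors ask for a version that allows singularities, and for the removal of integrality. In the Fano case the singular version is known by algebraic methods \cite{LWX,BX}. On surfaces, real classes are treated in \cite{CLWZ} for smooth limits, and in \cite{LWZ} for orbifold limits of the Calabi flow under an energy bound. See \cite{DN} for applications of the smooth theorem to moduli. In general one must expect much worse limits. In Donaldson's conjectural picture \cite{D4} the manifold breaks into several complete pieces and a collapsed part. Tian and Zhang \cite[\S3]{TZ} exhibit a K-energy minimizing sequence, on a fivefold found by J.~Liu, that breaks into two complete cscK manifolds with cusps.

Our aim is to prove uniqueness for limits of all these kinds. We write $\Vol=\int\omega^n$ and $V=\alpha^n$.

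\begin{defi}
A \emph{limit} of a sequence $\omega_i\in\alpha$ is an $n$-dimensional K\"ahler manifold $(U,J_U,\omega_U)$, possibly incomplete or disconnected, with smooth embeddings $\iota_i$ into $X$ of open sets exhausting $U$, such that $\iota_i^*\omega_i\to\omega_U$ and $\iota_i^*J\to J_U$ uniformly on compact sets. The limit is \emph{exhaustive} if the rest of $X$ collapses: for some $\rho>0$,
\[
\inf_{K\subset U\text{ compact}}\ \limsup_{i\to\infty}\ \sup_{x\in X}\ \Vol_{\omega_i}\big(B_{\omega_i}(x,\rho)\setminus\iota_i(K)\big)=0 .
\]
\end{defi}

Every limit of volume $V$ is exhaustive. Recall that $U$ is \emph{parabolic} if there are $h_j\in C_c^\infty(U,[0,1])$ with $h_j\to1$ pointwise and $\int|\nabla h_j|^2\to0$. Complete manifolds of finite volume are parabolic, and so are regular parts of compact spaces whose singular set has zero capacity.

\begin{thm}\label{main}
Let $\alpha$ be any K\"ahler class whose K-energy is bounded below, and let $U,U'$ be limits of two K-energy minimizing sequences. Then there is a holomorphic isometry $f:U^\circ\to U'^\circ$ between open subsets of $U$ and $U'$ with the following properties.
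\begin{enumerate}
\item $\Vol(U^\circ)\ge\Vol(U)+\Vol(U')-V$.
\item If $U$ is exhaustive, then $U'\setminus U'^\circ$ has measure zero. If $U$ is also complete, then $U'^\circ=U'$. The same holds with $U$ and $U'$ exchanged.
\item If both limits are exhaustive and parabolic, then $f$ extends to an isometry of their metric completions.
\end{enumerate}
\end{thm}

Thus two exhaustive limits are isomorphic away from closed null sets, and two complete exhaustive limits are isomorphic. In the example of \cite{TZ} the two pieces carry the full volume. So every limit of every minimizing sequence in that class, symmetric or not, is an open subset of their disjoint union.

\begin{rmk}
If a minimizing sequence converges smoothly on $U$, compactly supported variations show that $U$ is cscK. Once singularities are allowed, it is not enough to assume only that the limit is cscK. On an elliptic curve, the flat metric and the flat metrics with cone angles $\pi$ and $3\pi$ are all full-volume limits from the same class. For compact smooth cscK limits the minimizing hypothesis is automatic, which gives the next statement.
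\end{rmk}

\begin{cor}\label{smooth}
Let $\alpha$ be any K\"ahler class, and let $X_0$ be a cscK manifold adjacent to $\alpha$. Then $\M$ is bounded below, and every limit of every minimizing sequence is isomorphic to an open subset of $X_0$. Every cscK manifold adjacent to $\alpha$ is isomorphic to $X_0$.
\end{cor}

For a K\"ahler form $\chi\in\alpha$ and $s>0$, Chen's continuity path $\omega_s^\chi\in\alpha$ is defined by $S(\omega)-\underline S=s(\tr_\omega\chi-n)$.

\begin{cor}\label{paths}
The conclusions of Theorem \ref{main} hold in the following cases.
\begin{enumerate}
\item $\M$ is bounded below, and each of $U,U'$ is a limit of a continuity path along some $s_i\to0$, or of a global Calabi flow along some $t_i\to\infty$. The reference forms, initial metrics and sequences are arbitrary.
\item $U$ and $U'$ are limits of $\omega_{s_i}^\chi$ and $\omega_{s_i}^{\chi'}$ for the same $s_i\to0$. Here no lower bound on $\M$ is needed.
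\end{enumerate}
\end{cor}

There is also a version for extremal metrics (Theorem \ref{general}). We do not prove that limits exist, and we do not treat sequences that minimize only the Calabi energy.

The proof in \cite{CS} uses a Kuranishi slice and a {\L}ojasiewicz inequality at the limit. Neither is available here, so we compare two almost minimizers directly. We replace $\omega$ by the solution of $\eta=\omega-T\Ric(\eta)$, which has Ricci curvature bounded below. This is the equation of \cite{Ru,LT}; a related regularization of the K-energy appears in \cite{DZ}. We show that the Monge--Amp\`ere energy of $\eta$ is almost affine along an approximate geodesic between almost minimizers. Its second derivative controls the variation of the heat kernel of $\eta$, with constants independent of the length of the geodesic. This step uses the observation of Semmes and Donaldson \cite{Se,D3} that a geodesic gives a holomorphic curve of complex structures. Finally we let $T\to0$.

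Section 2 collects the functionals and formulas we need. Section 3 compares the volume forms of $\omega$ and $\eta$, and Section 4 treats geodesics. Section 5 proves the stability inequality. Section 6 studies the limit $T\to0$, and Section 7 proves the results above. Section 8 lists open problems. The estimates for the resolvent are proved in the appendix.

\section{The space of K\"ahler potentials}

We write $dd^c=\sqrt{-1}\p\bar\p$, $\Ric(\nu)=-dd^c\log\nu$ for a volume form $\nu$, and $S=\tr_\omega\Ric(\omega)$. The Riemannian metric of $\omega$ is normalized as $2\omega(\cdot,J\cdot)$, so that $\Delta=\tr_\omega dd^c$ is its Laplace--Beltrami operator.

Fix a compact torus, possibly trivial, acting holomorphically on $X$, and an invariant K\"ahler form $\omega_*\in\alpha$ for which the action is Hamiltonian. All potentials will be invariant. Let $\H$ be the space of smooth $u$ with $\omega_u=\omega_*+dd^cu>0$, and let $\mathbf m_u$ be the moment map, normalized to have a fixed image. Take a closed invariant $(1,1)$-form $\chi\ge0$ and a smooth function $\ell$ on the moment polytope with $|\ell|\le\Lambda$. Define $\K$ by
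\begin{equation}\label{K}
d\K_u(\dot u)=\int\dot u\,\big(\ell(\mathbf m_u)+\tr_{\omega_u}\chi-S(\omega_u)\big)\,\omega_u^n .
\end{equation}
The K-energy is the case $\chi=0$, $\ell=\underline S$. The relative K-energy is the case where $\chi=0$ and $\ell$ is the extremal affine function. We assume that $\K$ is bounded below and put $\delta(u)=\K(u)-\inf_\H\K$. We shall prove the following form of Theorem \ref{main}.

\begin{thm}\label{general}
Let $\K_i$ be functionals of the form \eqref{K}, each bounded below, with the same torus and the same $\Lambda$. If $\delta_i(\omega_i)+\delta_i(\omega_i')\to0$, then the conclusions of Theorem \ref{main} hold for any limits $U$ of $\omega_i$ and $U'$ of $\omega_i'$.
\end{thm}

\paragraph{Variation formulas.}
Let $u_t$, $0\le t\le1$, be a smooth path in $\H$, and write $\omega_t=\omega_{u_t}$. For any volume form $\nu$, integration by parts gives the Chen--Tian formula
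\begin{equation}\label{chen}
\K(u_1)-\K(u_0)=\Big[\int\log\frac{\omega_t^n}{\nu}\,\omega_t^n\Big]_0^1
+\int_0^1\!\!\int\dot u\,\big(n(\chi-\Ric\nu)\wedge\omega_t^{n-1}+\ell\,\omega_t^n\big)\,dt .
\end{equation}
Put $t=\zeta+\bar\zeta$, and let $\Omega=\omega_*+dd^cu$ on the product of $X$ with the $\zeta$-strip. Set
\[
c=\ddot u-|\nabla\dot u|^2,\qquad A=\nabla^{2,0}\dot u,\qquad W=\p_\zeta-\nabla^{1,0}\dot u .
\]
Then $W$ is $\Omega$-orthogonal to the fibres and $\Omega(W,\bar W)=c$. The Bochner formula gives Schumacher's identity \cite{Sc}
\begin{equation}\label{schu}
(dd^c\log\omega_t^n)(W,\bar W)=\Delta c+|A|^2 .
\end{equation}
Suppose $c>0$, and let $\mu_t$ be a smooth family of volume forms. Then
\begin{equation}\label{second}
\frac{d^2}{dt^2}\Big(\K(u_t)+\int\log\frac{\mu_t}{\omega_t^n}\,\omega_t^n\Big)
=\int\big(\tr_\Omega(dd^c\log\mu+\chi)+\ell\big)\,c\,\omega_t^n .
\end{equation}
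This follows from \eqref{chen} and the usual fibre integral formulas; see \cite{BB}, and \cite{BWN} for the term in $\ell$.

The Monge--Amp\`ere energy, defined by $d\E=\omega_u^n$, satisfies $\E(u_t)''=\int c\,\omega_t^n$. It is concave on affine segments, and for $\hat u\le u$,
\begin{equation}\label{E}
\frac1{n+1}\int(u-\hat u)\,\omega_{\hat u}^n\le\E(u)-\E(\hat u)\le\int(u-\hat u)\,\omega_{\hat u}^n .
\end{equation}
By Chen \cite{Ch}, any two points of $\H$ are joined by a unique smooth \emph{$\epsilon$-geodesic}, a path with $c\,\omega_t^n=\epsilon\,\omega_*^n$. Along it $u_t$ and $\tr_{\omega_*}\omega_t$ are bounded independently of $\epsilon\in(0,1]$.

\paragraph{The regularized metric.}
Take $T>0$ so small that
\[
\theta=\omega_*-T\Ric(\omega_*)>0,\qquad k:=2T(\Lambda+1)\le1 .
\]
Let $\H_\theta$ and $\E_\theta$ be the corresponding space and energy for $\theta$, and let $V_T=\int\theta^n$. For $u\in\H$ and $w\in\H_\theta$ put $\eta_w=\theta+dd^cw$ and
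\begin{equation}\label{nu}
\nu(u,w)=e^{(w-u)/T}\omega_*^n,\qquad\text{so that}\qquad T\Ric\nu(u,w)=\omega_u-\eta_w .
\end{equation}
By the Aubin--Yau theorem there is a unique $v=v(u)\in\H_\theta$ with $\eta_v^n=\nu(u,v)$. It depends smoothly and monotonically on $u$. The metric $\eta=\eta(u):=\eta_v$ satisfies $T\Ric(\eta)=\omega_u-\eta>-\eta$. Define
\[
\F(u)=\E_\theta(v(u)).
\]
Differentiating the equation gives $\dot v-T\Delta_\eta\dot v=\dot u$. Hence $d\F=\eta^n$. On an affine segment $\F''=\int(\dot v-T\Delta\dot v)\Delta\dot v\,\eta^n\le0$. Therefore
\begin{equation}\label{F}
\int(u-\hat u)\,\eta(u)^n\le\F(u)-\F(\hat u)\le\int(u-\hat u)\,\eta(\hat u)^n .
\end{equation}

In Sections 3--5 and the appendix $T$ is fixed, and $C$ depends only on $(X,\alpha)$, $\Lambda$ and $T$. In particular it does not depend on the metrics. Constants in $O(\cdot)$ may depend on the metrics.

\section{Volume forms of almost minimizers}

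For a cscK metric the maximum principle gives $\eta^n\le e^k\omega^n$. We prove an integral version for almost minimizers by constructing a competitor. Put $\vartheta=k/(3(n+1)^2)$ and $\sigma=\vartheta T$. We write $x^\pm=\max(\pm x,0)$.

\begin{lem}\label{comp}
Let $u\in\H$, $w\in\H_\theta$ and $\eps>0$. Put $\omega=\omega_u$, $\nu=\nu(u,w)$ and $F=\log(\nu/\omega^n)$. There is a smooth $\varphi\ge0$ such that $\hat u=u-\sigma\varphi\in\H$, and $\hat\omega=\omega_{\hat u}$ satisfies
\begin{gather}
e^{-\varphi}\max(\omega^n,e^{-k}\nu)\le\hat\omega^n,\label{c1}\\
\K(\hat u)+\frac12\int\varphi\,\hat\omega^n\le\K(u)+\int(F-k)^+\omega^n+\eps.\label{c2}
\end{gather}
If $w=v(u)$, we may also require
\begin{equation}\label{c3}
\K(\hat u)+\sigma\int\varphi\,\hat\omega^n\le\K(u)+\eps .
\end{equation}
\end{lem}

\begin{proof}
Choose a smooth invariant $g$ with $0\le g-(F-k)^+\le\eps'$. By the Aubin--Yau theorem we can solve $\hat\omega^n=e^{g-\varphi}\omega^n$. The maximum principle gives $0\le\varphi\le\max g$, and \eqref{c1} is clear. Put $y=(F-k)^+-\varphi$, so that $\hat\omega^n=e^{y+O(\eps')}\omega^n$. The estimates below hold up to errors $O(\eps')$, which we omit; at the end we take $\eps'$ small.

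Let $a=\int\varphi\,\omega^n$ and $\hat a=\int\varphi\,\hat\omega^n$. Since $\hat\omega-\omega=-\sigma dd^c\varphi$, integration by parts gives
\begin{equation}\label{mixed}
a\le\int\varphi\,\omega^j\wedge\hat\omega^{n-j}\le\hat a\qquad(0\le j\le n).
\end{equation}
Apply \eqref{chen} along the affine path $\omega_t$ from $\omega$ to $\hat\omega$. We have $y-F=(k-F)^+-k-\varphi$, and $y=-\varphi$ where $F\le k$. So the entropy term equals
\[
\int(y-F)\,\hat\omega^n+\int F\omega^n=-\hat a+\int\big((F-k)^+-(k-F)^+(1-e^{-\varphi})\big)\omega^n .
\]
Define $\Theta\ge0$ by $\Theta\,\omega^n=n\int_0^1\eta_w\wedge\omega_t^{n-1}dt$. By \eqref{nu}, \eqref{mixed} and $\chi\ge0$, the remaining term is at most
\[
\vartheta(n+T\Lambda)\,\hat a-\vartheta\int\varphi\,\Theta\,\omega^n .
\]
As $\vartheta(n+T\Lambda)\le\frac12$, this proves \eqref{c2}.

Now let $w=v(u)$. Add $\sigma\hat a$ to the two terms. The coefficient of $\hat a$ becomes $-1+\vartheta(n+k/2)<0$, so we may replace $\hat a$ by $a$. Using $\int(e^y-1)\omega^n=0$, we see that \eqref{c3} follows from the pointwise inequality
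\begin{equation}\label{point}
\vartheta\varphi\,(n+k/2-\Theta)\le(e^y-1-y)+(k-F)^+(1-e^{-\varphi}).
\end{equation}
Here $\eta_w^n=e^F\omega^n$ and $\omega_t^n\ge e^{-y^-}\omega^n$. The arithmetic--geometric mean inequality gives $\Theta\ge ne^{F/n-y^-}\ge n+F-ny^-$. Hence
\[
n+k/2-\Theta\le\min\big(n+1,\ k/2-F+ny^-\big).
\]
There are three cases.
\begin{itemize}
\item If $F\le k/2$, then $y=-\varphi$. The right side of \eqref{point} is at least $k\varphi/2\ge\vartheta(n+1)\varphi$.
\item If $F\ge k/2+ny^-$, the left side is nonpositive.
\item Otherwise $y<0$ and $\varphi=(F-k)^++y^-\le(n+1)y^-$. The left side is at most $\vartheta(n+1)^2y^-\min(1,y^-)\le\frac13y^-\min(1,y^-)\le e^y-1-y$.\qedhere
\end{itemize}
\end{proof}

\begin{lem}\label{lip}
If $u_0\le u$ in $\H$, then
\[
\F(u)-\F(u_0)\le e^k(n+1)\big(\E(u)-\E(u_0)+\delta(u_0)\big).
\]
\end{lem}

\begin{proof}
Define $u_{j+1}=u_j-\sigma\varphi_j$ by Lemma \ref{comp}, with $w=v(u_j)$ and error $2^{-j-1}\eps$. By \eqref{c3} and \eqref{E},
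\[
\E(u_0)-\E(u_j)\le\delta(u_0)+\eps .
\]
So $u_j$ decreases to a potential $u_\infty$ of finite energy, and $\varphi_j\to0$ almost everywhere. Finite energy potentials have zero Lelong numbers \cite{GZ}, so $e^{-u_\infty}\in L^p$ for all $p<\infty$ by Skoda's theorem.

Write $\eta_j=\eta(u_j)$. By monotonicity, \eqref{F} and \eqref{c1},
\[
\F(u)-\F(u_0)\le\int(u-u_j)\,\eta_j^n
\le e^k\!\int(u-u_{j+1})\,\omega_{u_{j+1}}^n+\int(u-u_j)(1-e^{-\varphi_j})\,\eta_j^n .
\]
Since $\eta_j^n\le e^{(v(u_0)-u_\infty)/T}\omega_*^n$, the last integral tends to zero by dominated convergence. Bound the other one by \eqref{E}, and let $\eps\to0$.
\end{proof}

\begin{cor}\label{vol}
In the notation of Lemma \ref{comp}, with $\eta=\eta(u)$,
\begin{equation}\label{v1}
\int\varphi\,\eta^n+\int e^{-\varphi}(e^{-k}\nu-\omega^n)^+\le C\Big(\delta(u)+\int(F-k)^+\omega^n+\eps\Big).
\end{equation}
Moreover, every $u\in\H$ satisfies
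\begin{equation}\label{v2}
\int(e^{-k}\eta^n-\omega^n)^+\le C\delta(u).
\end{equation}
\end{cor}

\begin{proof}
Let $\beta$ be the bracket in \eqref{v1}. By \eqref{c2}, $\delta(\hat u)\le\beta$ and $\hat a\le C\beta$. By \eqref{F}, Lemma \ref{lip} and \eqref{E},
\[
\sigma\int\varphi\,\eta^n\le\F(u)-\F(\hat u)\le C\beta .
\]
By \eqref{c1} and \eqref{mixed}, the second integral in \eqref{v1} is at most $\int(1-e^{-\varphi})\omega^n\le\hat a$. This proves \eqref{v1}.

For $w=v(u)$ we have $\nu=\eta^n$, and by \eqref{c3} the same argument works with $\beta=\delta(u)+\eps$. Since $1\le e^{-\varphi}+\varphi$, we obtain \eqref{v2}.
\end{proof}

\section{Almost linearity along geodesics}

Fix $u_0,u_1\in\H$ and put $\bar\delta=\frac12(\delta(u_0)+\delta(u_1))$. Let $u_t$ be the $\epsilon$-geodesic joining them, and let $w_t$ be the $\epsilon$-geodesic in $\H_\theta$ from $v(u_0)$ to $v(u_1)$. Put $\nu_t=\nu(u_t,w_t)$ and $F_t=\log(\nu_t/\omega_t^n)$. The first lemma adapts the truncation argument of Berman--Berndtsson \cite{BB} and Chen--Li--P\u aun \cite{CLP}.

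\begin{lem}\label{convex}
Let $\gamma:\mathbb R\to\mathbb R$ be convex, with $0\le\gamma'\le1$ and $\gamma'=1$ near $+\infty$. Then $\G(t)=\K(u_t)+\int\gamma(F_t)\,\omega_t^n$ satisfies
\[
\G(1/2)\le\tfrac12(\G(0)+\G(1))+O(\epsilon).
\]
\end{lem}

\begin{proof}
By mollification we may assume that $\gamma$ is smooth. Apply \eqref{second} to $\mu_t=e^{\gamma(F_t)}\omega_t^n$. Convexity of $\gamma$ gives
\[
dd^c\log\mu\ge(1-\gamma')\,dd^c\log\omega_t^n+\gamma'\,dd^c\log\nu .
\]
We have $T\,dd^c\log\nu=(\theta+dd^cw)-\Omega\ge-\Omega$. By \eqref{schu} and $c=\epsilon\,\omega_*^n/\omega_t^n$,
\[
\tr_\Omega dd^c\log\omega_t^n=\frac{\Delta c+|A|^2}{c}-S\ge\Delta\log c-S=-\tr_{\omega_t}\Ric(\omega_*).
\]
Where $\gamma'(F_t)<1$, the function $F_t$ is bounded above. There $\omega_t^n/\omega_*^n$ is bounded below, so by Chen's estimates $\tr_{\omega_t}\omega_*$ is bounded, uniformly in $\epsilon$. Thus $\G''\ge-O(1)\int c\,\omega_t^n=-O(\epsilon)$.
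\end{proof}

\begin{prop}\label{affine}
$\frac12(\F(u_0)+\F(u_1))-\F(u_{1/2})\le C\bar\delta+O(\epsilon)$.
\end{prop}

\begin{proof}
We drop the subscript $1/2$, and write $\beta$ for any quantity of the form $C\bar\delta+O(\epsilon)$. At the endpoints $\nu_t=\eta(u_t)^n$.

First take $\gamma(x)=(x-k)^+$. Since $\gamma(x)\le(e^{x-k}-1)^+$, inequality \eqref{v2} bounds $\int\gamma(F_t)\omega_t^n$ at the endpoints. Lemma \ref{convex} gives
\[
\delta(u)+\int(F-k)^+\omega^n\le\beta .
\]
Next take $\gamma(x)=\min(e^{x-k},1)+(x-k)^+$, which is convex and at most $e^{x-k}$. We get
\[
\int\min(e^{-k}\nu,\omega^n)\le e^{-k}V_T+\beta .
\]
Let $\varphi$ be given by Lemma \ref{comp} for $(u,w)$, with $\eps=\epsilon$. These two bounds and \eqref{v1} yield
\[
\int\varphi\,\eta^n\le\beta,\qquad\int e^{-\varphi}\nu\le V_T+\beta,
\]
where $\eta=\eta(u)$. By concavity of $\E_\theta$ and $\log x\le x-1$,
\[
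\frac{\E_\theta(w)-\F(u)}{T}\le\int\log\frac{\nu}{\eta^n}\,\eta^n
\le\int e^{-\varphi}\nu-V_T+\int\varphi\,\eta^n\le\beta .
\]
Finally $\E_\theta(w_t)''=\epsilon V_T$, so $\E_\theta(w)=\frac12(\F(u_0)+\F(u_1))+O(\epsilon)$.
\end{proof}

\section{Stability of the heat kernel}

Let $\eta$ be a K\"ahler metric with $T\Ric(\eta)\ge-\eta$. All integrals and kernels in this section and the appendix refer to the measure $\eta^n$. Put
\[
\lambda=4n/T,\qquad R=\lambda(\lambda-\Delta)^{-1},\qquad m_0=4n+1,\qquad N=3m_0 .
\]
Let $r_m(x,y)$ be the kernel of $R^m$. It is symmetric and positive, and has integral one in each variable. Gradients of kernels are taken in the first variable.

\begin{lem}\label{LY}
For $m\ge m_0$,
\[
|\nabla r_m|\le\sqrt{3\lambda}\,r_m,\qquad r_{m-1}\le3r_m,\qquad|\Delta r_m|\le2\lambda r_m .
\]
Moreover $\nabla R$ has norm at most $C$ on $L^1$, $L^2$ and $L^\infty$, and so does the operator with kernel $|\nabla r_1|$.
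\end{lem}

\begin{proof}
The Li--Yau inequality \cite{LY} for the heat kernel $p_\tau$ gives
\[
|\nabla p_\tau|^2/p_\tau\le2\p_\tau p_\tau+(4n/\tau+\lambda)\,p_\tau .
\]
We have $r_m=\frac{\lambda^m}{(m-1)!}\int_0^\infty\tau^{m-1}e^{-\lambda\tau}p_\tau\,d\tau$ and $\Delta r_m=\lambda(r_m-r_{m-1})$. Integrating in $\tau$ and using Cauchy--Schwarz, we find
\[
\frac{|\nabla r_m|^2}{r_m}\le3\lambda r_m-\Big(2-\frac{4n}{m-1}\Big)\lambda r_{m-1}.
\]
This proves the three pointwise bounds. Integrating the Li--Yau inequality in either space variable gives $\int|\nabla p_\tau|\le(4n/\tau+\lambda)^{1/2}$. So $|\nabla r_1|$ has integral at most $C$ in each variable, and Schur's test applies.
\end{proof}

Write $P=R^N$, $r=r_N$, and from now on $r_x=r(\cdot,x)$ for $x\in X$. Define the Poisson bracket by $\{G,H\}\eta^n=n\,dG\wedge dH\wedge\eta^{n-1}$. Then $|\{G,H\}|\le2|\nabla G||\nabla H|$, and $\int G_1\{G_2,G_3\}$ is totally antisymmetric. We record both the metric and the symplectic form in one function on $X^3$:
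\[
\kappa_\eta(x,y,z)=\int r_x\Big(r_yr_z+\frac1{12\lambda}\{r_y,r_z\}\Big).
\]
By Lemma \ref{LY}, $\kappa_\eta$ lies between $\frac12$ and $\frac32$ times $\int r_xr_yr_z$. Its integral in $z$ is $r_{2N}(x,y)$. Its part antisymmetric in $(y,z)$ is the kernel of the form $\frac1{12\lambda}\int PH_1\{PH_2,PH_3\}$.

\begin{thm}\label{stab}
For any $u_0,u_1\in\H$,
\[
\inf_f\big\|\kappa_{\eta(u_0)}-f^*\kappa_{\eta(u_1)}\big\|_{L^1(X^3)}^2\le C\big(\delta(u_0)+\delta(u_1)\big),
\]
where $f$ runs over the diffeomorphisms with $f^*\eta(u_1)=\eta(u_0)$.
\end{thm}

Let $u_t$ be the $\epsilon$-geodesic, $v_t=v(u_t)$ and $\eta_t=\eta(u_t)$. Now let $c$, $A$, $W$ be the quantities of Section 2 \emph{for the path $v_t$}. On the total space $T\,dd^c\log\eta_t^n=(\theta+dd^cv)-\Omega$. So \eqref{schu} gives
\[
c-T\Delta c=T|A|^2+\Omega(W,\bar W)\ge T|A|^2 .
\]
Hence $c\ge0$. Put $q(t)=\F(u_t)''=\int c$. Integrating the equation, and using $c=R(c-\Delta c/\lambda)$ for the gradient term, we get
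\begin{equation}\label{q}
\int\big(|A|^2+c+|\nabla c|+|\Delta c|\big)\le Cq .
\end{equation}

Pull everything back by the flow of $-\nabla\dot v$. The symplectic form becomes the fixed form $\eta_0$, and the complex structure becomes a path $J_t$. Let $h_t$ be the pullback of $\dot v$; then $\dot h$ is the pullback of $c$. The vector field $Z_t=-J_t\nabla h_t$ satisfies $\iota_{Z_t}\eta_0=\frac12dh_t$. Integrability gives $L_{JY}J=JL_YJ$ for the Lie derivative along any vector field $Y$. Thus $\dot J=-JL_ZJ$ and $|\dot J|\le C|A|$. Differentiating once more,
\[
\ddot J+L_Z^2J=2J\dot J^2-L_{\nabla c}J .
\]
Fix $t_0$ and define $J_{t,s}=\exp(sZ_{t_0})^*J_t$. Let $D$ stand for $\p_t$ or $\p_s$, and $\L=\p_t^2+\p_s^2$, all evaluated at $(t_0,0)$. The volume form is fixed and the inverse metric is linear in $J$. Therefore
\begin{equation}\label{varDelta}
D\Delta=\dv B\nabla,\qquad\L\Delta=\dv(B'+B_c)\nabla .
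\end{equation}
Here the tensors are symmetric, $|B|\le C|A|$, $|B'|\le C|A|^2$, and $B_c$ is a fixed multiple of $\operatorname{Re}\nabla^{2,0}c$.

For a kernel $Q$ write $[Q](x)=\int|Q(x,y)|\,dy$. The next lemma is proved in the appendix.

\begin{lem}\label{var}
$\displaystyle\iint\frac{|Dr|^2}{r}+\int[Dr]^2+\int[\nabla Dr]^2+\iint|\L r|\le Cq(t_0)$.
\end{lem}

\begin{proof}[Proof of Theorem \ref{stab}]
Let $\kappa_{t,s}$ be the function associated with $(\eta_0,J_{t,s})$, and $\kappa_t=\kappa_{t,0}$. We first claim that
\begin{equation}\label{varkappa}
\int_{X^3}\Big(\frac{|D\kappa|^2}{\kappa}+|\L\kappa|\Big)\le Cq(t_0).
\end{equation}
The bracket does not depend on $(t,s)$. By antisymmetry we can always move one differentiated factor outside it. So Lemma \ref{LY} bounds $|D\kappa|$ by $C\int|Dr_x|r_yr_z$ and its permutations. By Cauchy--Schwarz,
\[
\Big(\int|Dr_x|r_yr_z\Big)^2\le2\kappa\int\frac{|Dr_x|^2}{r_x}\,r_yr_z .
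\]
Likewise $|\L\kappa|$ is bounded by permutations of
\[
C\int|\L r_x|r_yr_z+C\int|Dr_x|\big(|Dr_y|+|\nabla Dr_y|\big)r_z .
\]
Integrating over $X^3$ and using Lemma \ref{var} proves \eqref{varkappa}.

Let $\Gamma(a,b)=(a-b)^2/(a+b)$. For $a,b>0$ we have $|\p_a\Gamma|\le3$ and $0\le\p_a^2\Gamma\le8/a$. For a symplectomorphism $f$ of $\eta_0$ put
\[
\Psi_f(t,s)=\int_{X^3}\Gamma(\kappa_{t,s},f^*\kappa_{1/2}),\qquad\Psi(t)=\inf_f\Psi_f(t,0).
\]
By \eqref{varkappa}, $\L\Psi_f\le Cq(t_0)$. The map $(t,s)\mapsto\kappa_{t,s}$ is smooth with values in the positive continuous functions. So the $\Psi_f$ are locally bounded in $C^3$, uniformly in $f$. In particular $\Psi$ is continuous, and Taylor's formula gives, uniformly in $f$,
\[
\sum_\pm\big(\Psi_f(t_0\pm d,0)+\Psi_f(t_0,\pm d)\big)\le4\Psi_f(t_0,0)+Cq(t_0)d^2+O(d^3).
\]
Since $\exp(sZ_{t_0})$ is symplectic, $\Psi_f(t,s)\ge\Psi(t)$ for every $s$. Taking the infimum over $f$, we obtain
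\[
\Psi(t_0+d)+\Psi(t_0-d)-2\Psi(t_0)\le Cq(t_0)d^2+O(d^3).
\]
Thus $\Psi(t)-C\F(u_t)$ is concave. As $\Psi(1/2)=0$, Proposition \ref{affine} gives $\Psi(0)+\Psi(1)\le C\bar\delta+O(\epsilon)$.

Finally $(\int|a-b|)^2\le\int(a+b)\int\Gamma(a,b)$, and each $\kappa$ has mass $V_T$. Compose the symplectomorphisms at the two ends, and let $\epsilon\to0$.
\end{proof}

\section{Removing the regularization}

Take the sequences of Theorem \ref{general}. We now let $T=T_i$ tend to zero, and write $\eta_i,\eta_i'$ for the regularizations of $\omega_i,\omega_i'$. If $T_i\to0$ slowly enough, \eqref{v2} gives
\begin{equation}\label{TV}
\int|\eta_i^n-\omega_i^n|\to0,\qquad\int|\eta_i'^n-\omega_i'^n|\to0,
\end{equation}
because $k\to0$ and $V_T\to V$. We may also arrange, by Theorem \ref{stab}, that there are diffeomorphisms $f_i$ with
\begin{equation}\label{close}
f_i^*\eta_i'=\eta_i,\qquad\|\kappa_{\eta_i}-f_i^*\kappa_{\eta_i'}\|_{L^1}\le T_i^2 .
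\end{equation}
If $U$ is exhaustive, we slow $T_i$ further so that there are compact sets $K_i\subset U$ with
\begin{equation}\label{slow}
\sup_x\Vol_{\omega_i}\big(B_{\omega_i}(x,\rho)\setminus\iota_i(K_i)\big)\le T_i^{2n+3},\qquad
\iota_i^*\omega_i^n\le(1+T_i)\,\omega_U^n\ \text{ on }K_i .
\end{equation}
We do the same for $U'$. From now on constants are independent of $i$, and the lemmas apply to both sequences.

\begin{lem}\label{L1}
For $1\le p\le n$, $\iota_i^*\eta_i^p\to\omega_U^p$ in $L^1_{loc}(U)$.
\end{lem}

\begin{proof}
Consider the eigenvalues of $\eta_i$ relative to $\omega_i$, and the measure $\omega_i^n$. The mean of their $p$-th elementary symmetric function $e_p$ is cohomological and tends to $\binom np$. By \eqref{TV}, $e_n\to1$ in $L^1$. Hence the nonnegative function $e_1-ne_n^{1/n}$ tends to zero in $L^1$, and all the eigenvalues tend to $1$ in measure. By Scheff\'e's lemma $e_p\to\binom np$ in $L^1$. Since $|\eta_i^p-\omega_i^p|_{\omega_i}\le C(1+e_p)$, the claim follows.
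\end{proof}

Let $E_i(G)=\int|\nabla G|^2\eta_i^n$ and $E_U(G)=\int|\nabla G|^2\omega_U^n$, and use the same letters for the bilinear forms. For $h\in C_c^\infty(U)$ let $h^i$ be $h\circ\iota_i^{-1}$, extended by zero. Since $E_i(G)=n\int dG\wedge d^cG\wedge\eta_i^{n-1}$, Lemma \ref{L1} gives $E_i(h^i)\to E_U(h)$.

\begin{lem}\label{compact}
Let $G_i\in C^\infty(X)$ be uniformly bounded, with $E_i(G_i)$ bounded. Along a subsequence, $G_i\circ\iota_i$ converges in $L^1_{loc}(U)$ to some $G\in W^{1,2}(U)$, and
\[
E_U(G)\le\liminf E_i(G_i),\qquad E_i(G_i,h^i)\to E_U(G,h)\quad\text{for }h\in C_c^\infty(U).
\]
\end{lem}

\begin{proof}
We work on $U$ and omit $\iota_i$. The closed forms $\beta_i=\eta_i^{n-1}$ converge to $\beta=\omega_U^{n-1}$ in $L^1_{loc}$. For a compactly supported $1$-form $\gamma$, Cauchy--Schwarz gives
\[
\Big|n\int dG_i\wedge\gamma\wedge\beta_i\Big|\le2E_i(G_i)^{1/2}\Big(\int|\gamma|^2_{\eta_i}\eta_i^n\Big)^{1/2}.
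\]
The last integral is linear in $\beta_i$. So $dG_i\wedge\beta_i$ is bounded in $L^1_{loc}$. Now
\[
dG_i\wedge\beta=dG_i\wedge\beta_i+d\big(G_i(\beta-\beta_i)\big).
\]
In Darboux coordinates this reads $\nabla G_i=a_i+\dv b_i$, with $a_i$ bounded in $L^1$ and $b_i\to0$ in $L^1$.

We conclude as in Allard's constancy lemma \cite{Al}. Multiply $G_i$ by a cutoff, which preserves the form of the equation, and regard it as a function on a flat torus. Up to its mean it equals $\Delta^{-1}\dv a_i+\Delta^{-1}\dv\dv b_i$. The first term is precompact in $L^1$. The second tends to zero in measure, by the weak type $(1,1)$ estimate for singular integrals. As the $G_i$ are bounded, a subsequence converges in $L^1_{loc}$.

For smooth compactly supported $\gamma$,
\[
\int dG_i\wedge\gamma\wedge\beta_i=-\int G_i\,d\gamma\wedge\beta_i\longrightarrow-\int G\,d\gamma\wedge\beta .
\]
Together with $\iota_i^*J\to J_U$, this shows that $\int\langle dG_i,\gamma\rangle\eta_i^n$ tends to the distributional pairing of $dG$ with $\gamma$. Also $\int|\gamma|^2\eta_i^n\to\int|\gamma|^2\omega_U^n$. Both assertions follow.
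\end{proof}

The last lemma locates the non-collapsed part of $\eta_i$. Let $\mathsf v_i(x)$ be the $\eta_i$-volume of $B_{\eta_i}(x,\sqrt{T_i})$. A similar use of volume closeness and the segment inequality appears in \cite{GSS}.

\begin{lem}\label{thick}
Let $K\subset U$ be compact.
\begin{enumerate}
\item $\eta_i^n\{x\in\iota_i(K):\mathsf v_i(x)<T_i^{2n+1}\}\to0$.
\item If $U$ is exhaustive, then
\[
\limsup\eta_i^n\{x\notin\iota_i(K):\mathsf v_i(x)\ge T_i^{2n+2}\}\le\Vol(U\setminus K).
\]
\end{enumerate}
\end{lem}

\begin{proof}
(1) Work in a coordinate ball of $U$, and consider pairs $(x,z)$ with $|z|\le T_i$. Integrating along straight segments and using Lemma \ref{L1}, we get $\int d_{\eta_i}(x,x+z)\,dx\le CT_i$. So, except for a fraction $o(1)$ of the pairs, $d_{\eta_i}(x,x+z)<\sqrt{T_i}$, and $\eta_i^n\ge\frac12\omega_U^n$ at $x+z$. Hence $\mathsf v_i(x)\ge C^{-1}T_i^{2n}$ outside a set of measure $o(1)$.

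(2) Let $Y$ be the set of points outside $\iota_i(K_i)$ where $\mathsf v_i\ge T_i^{2n+2}$ and $\omega_i^n\ge\frac12\eta_i^n$. By \eqref{TV} and \eqref{slow} it suffices to show that $\eta_i^n(Y)\to0$. Suppose that $\eta_i^n(Y)\ge\eps>0$ along a subsequence.

Cover $Y$ by $\eta_i$-balls $B$ of radius $\sqrt{T_i}$, centred on a maximal $\sqrt{T_i}$-separated subset of $Y$. By Bishop--Gromov the balls $3B$ have bounded overlap. The function $\psi=1+\tr_{\eta_i}\omega_i$ has bounded integral, for cohomological reasons. So one of the balls satisfies
\[
\eta_i^n(Y\cap B)\ge C^{-1}\eps\int_{3B}\psi\,\eta_i^n\ge C^{-1}\eps\,T_i^{2n+2}.
\]
The $\omega_i$-length of an $\eta_i$-geodesic is at most the integral of $\psi$ along it. The Cheeger--Colding segment inequality \cite[Theorem 2.11]{CC} therefore gives
\[
\iint_{(Y\cap B)^2}d_{\omega_i}\le C\sqrt{T_i}\;\eta_i^n(Y\cap B)\int_{3B}\psi\,\eta_i^n .
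\]
So the mean of $d_{\omega_i}$ on $(Y\cap B)^2$ is at most $C\sqrt{T_i}/\eps$. For large $i$, some $\omega_i$-ball of radius $\rho$ contains half of $Y\cap B$, measured by $\eta_i^n$. This contradicts \eqref{slow}.
\end{proof}

\section{Proof of the main theorems}

\begin{proof}[Proof of Theorems \ref{main} and \ref{general}]
Let $U_+=U\cup\{\infty\}$ and $U'_+$ be the one-point compactifications. Extend $\iota_i^{-1}$ and $\iota_i'^{-1}$ by $\infty$. Push $\eta_i^n$ forward by $(\iota_i^{-1},\iota_i'^{-1}\circ f_i)$. Along a subsequence these measures converge to a measure $\pi$ of mass $V$ on $U_+\times U'_+$. Its marginals restrict to the volume measures of $U$ and $U'$.

\medskip\noindent\emph{Step 1: $\pi$ is a graph.}
Let $h\in C_c^\infty(U')$, and put $H_i=h^i\circ f_i$ and $G_i=P_iH_i$. For $x\ge0$,
\[
x\Big(1+\frac x\lambda\Big)^{-2N}\le\frac\lambda{2N}\Big(1-\Big(1+\frac x\lambda\Big)^{-2N}\Big)\le x .
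\]
By the spectral theorem and \eqref{close},
\begin{align*}
E_i(G_i)&\le\frac\lambda{2N}\langle H_i,(1-P_i^2)H_i\rangle\\
&=\frac\lambda{2N}\langle h^i,(1-P_i'^2)h^i\rangle+O(T_i)\le E_{U'}(h)+o(1).
\end{align*}
Also $\|G_i-H_i\|_2^2\le\langle H_i,(1-P_i^2)H_i\rangle\to0$. By Lemma \ref{compact}, $G_i\circ\iota_i$ and $H_i\circ\iota_i$ subconverge in $L^1_{loc}$ to some $G\in W^{1,2}(U)$. Approximating $G$ by continuous functions, we see that $h(y)=G(x)$ for $\pi$-almost every $(x,y)\in U\times U'_+$. In particular $G$ does not depend on the further subsequence.

Apply this to countably many $h$ separating the points of $U'_+$. It follows that on $U\times U'_+$ the measure $\pi$ is carried by the graph of a Borel map $f:U\to U'_+$, and
\begin{equation}\label{energy}
E_U(h\circ f)\le E_{U'}(h)\qquad\text{for all }h\in C_c^\infty(U').
\end{equation}
By symmetry we obtain $f':U'\to U_+$ with the same properties. Put $U^\circ=f^{-1}(U')$ and $U'^\circ=f'^{-1}(U)$. Modulo null sets, $f$ and $f'$ are inverse measure-preserving bijections between these sets. Their common volume is $\pi(U\times U')$, which gives (1).

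\medskip\noindent\emph{Step 2: $f$ is an isometry.}
Take $\psi,h\in C_c^\infty(U')$. Apply \eqref{energy} to $\psi\cos(jh)$ and $\psi\sin(jh)$, add, divide by $j^2$, and let $j\to\infty$. This gives
\[
\int_U(\psi\circ f)^2|\nabla(h\circ f)|^2\le\int_{U'}\psi^2|\nabla h|^2 .
\]
Let $\psi$ tend boundedly, almost everywhere, to the indicator of a Borel subset of $U'^\circ$. We get $|\nabla(h\circ f)|\le|\nabla h|\circ f$ almost everywhere on $U^\circ$. Outside $U^\circ$ the function $h\circ f$ vanishes, hence so does its gradient almost everywhere. So $h\circ f$ has a locally Lipschitz representative, with constant $\sup|\nabla h|$.

A countable family of such $h$ embeds the compact space $U'_+$ in a product of intervals. Hence $f:U\to U'_+$ has a continuous representative, which we fix. Then $U^\circ$ is open. Taking for $h$ smooth approximations of cut-off distance functions shows that $f$ is locally $1$-Lipschitz on $U^\circ$. The same holds for $f'$. Both graphs now equal the support of $\pi$ in $U\times U'$, so $f$ and $f'$ are inverse homeomorphisms between $U^\circ$ and $U'^\circ$. They preserve distances locally, and by the Myers--Steenrod theorem $f$ is a smooth Riemannian isometry.

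\medskip\noindent\emph{Step 3: $f$ is holomorphic.}
Let $h_1,h_2,h_3\in C_c^\infty(U'^\circ)$ and $\tilde h_a=h_a\circ f\in C_c^\infty(U^\circ)$. Let $G_{a,i}$ be the functions of Step 1. Since $\limsup E_i(G_{a,i})\le E_U(\tilde h_a)$, Lemma \ref{compact} gives $E_i(G_{a,i}-\tilde h_a^i)\to0$. With Lemma \ref{L1} this implies
\[
\int G_{1,i}\{G_{2,i},G_{3,i}\}\,\eta_i^n\longrightarrow\int_U\tilde h_1\{\tilde h_2,\tilde h_3\}\,\omega_U^n .
\]
In the same way, the corresponding integral of the functions $P_i'h_a^i$ tends to $\int_{U'}h_1\{h_2,h_3\}\,\omega_{U'}^n$. By \eqref{close} the two sequences differ by $O(T_i)$. So $f$ preserves Poisson brackets. A symplectic isometry is holomorphic.

\medskip\noindent\emph{Step 4: exhaustive limits.}
We use two bounds for $r_{2N}$, with dimensional constants. The gradient bound of Lemma \ref{LY} gives $r_{2N}(x,\cdot)\le C/\mathsf v(x)$. Laplacian comparison gives $\Delta\sqrt{T+d_x^2}\le C/\sqrt T$, and hence $\int d(x,y)r_{2N}(x,y)\,dy\le C\sqrt T$. So half the mass of $r_{2N}(x,\cdot)$ lies in $B(x,C\sqrt T)$, whose volume is at most $C\mathsf v(x)$ by Bishop--Gromov.

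Consequently, if $\mathsf v_i(x)<T_i^{2n+2}$ and $\mathsf v_i'(f_i(x))\ge T_i^{2n+1}$, then
\[
\int|r_{2N}-f_i^*r'_{2N}|(x,y)\,dy\ge\tfrac12-CT_i .
\]
By \eqref{close} such points $x$ have measure $o(1)$. Suppose that $U$ is exhaustive. Apply Lemma \ref{thick}(1) to $U'$ and Lemma \ref{thick}(2) to $U$. For compact sets $K\subset U$ and $K'\subset U'$ we obtain
\[
\limsup\eta_i^n\big(f_i^{-1}\iota_i'(K')\setminus\iota_i(K)\big)\le\Vol(U\setminus K).
\]
Hence $\pi(\{\infty\}\times U')=0$, which says that $U'^\circ$ has full measure in $U'$.

Suppose also that $U$ is parabolic, with cutoffs $h_j$. Let $\psi=\min(d_U(x,\cdot),L)$ for some $x\in U$ and $L>0$, where different components are at infinite distance. Inequality \eqref{energy} for $f'$ extends to compactly supported Lipschitz functions. Applied to $h_j\psi$, it shows that $\psi\circ f'\in W^{1,2}(U')$. Its gradient has norm at most $1$ almost everywhere, because $f'$ is a local isometry on an open set of full measure. So $f'|_{U'^\circ}$ is $1$-Lipschitz for the length distances of $U'$ and $U$.

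If $U$ is complete, $f'$ therefore never takes the value $\infty$, and $U'^\circ=U'$. This proves (2). If both limits are exhaustive and parabolic, $f$ preserves distances between dense subsets. This proves (3).
\end{proof}

\begin{proof}[Proof of Corollary \ref{smooth}]
Let $\iota_i:X_0\to X$ be diffeomorphisms with $\iota_i^*(J,\omega_i)\to(J_0,\omega_0)$. We show that $\omega_i$ is minimizing.

By the Hodge--Riemann relations, the $L^2$ norm on $H^2(X,\mathbb R)$ defined by $\omega_i$-harmonic forms depends only on $J$ and $\alpha$. The maps $\iota_i^*$ on $H^2$ are asymptotically isometric for this norm and that of $X_0$. They preserve the integral lattices, so only finitely many of them are distinct. Hence $\iota_i^*\alpha=[\omega_0]$ for large $i$. By Moser's argument we may assume that $\iota_i^*\omega_i=\omega_0$.

We now use the following result of \cite[\S5]{CS}, which does not need integrality. There are $C$ and $p>1$ such that, for every integrable $\omega_0$-compatible structure sufficiently close to $J_0$, the Calabi flow exists for all time, its Calabi energy satisfies $Ca(t)\le C(1+t)^{-p}$, and the K-energy decreases along it to its infimum. Thus $\M$ is bounded below, and
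\[
\M(\omega_i)-\inf\M=\int_0^\infty Ca_i(t)\,dt .
\]
Since $Ca_i(t)\le Ca_i(0)\to0$, this tends to zero by dominated convergence.

So $X_0$ is a complete exhaustive limit of a minimizing sequence, and so is any other adjacent cscK manifold. Apply Theorem \ref{main}(2).
\end{proof}

\begin{proof}[Proof of Corollary \ref{paths}]
Define $\mathcal J_\chi$ by $d\mathcal J_\chi=(\tr_\omega\chi-n)\omega^n$ and $\mathcal J_\chi(\chi)=0$, so that $\mathcal J_\chi\ge0$. The metric $\omega_s^\chi$ minimizes $\M+s\mathcal J_\chi$ \cite{BB}. If $\M$ is bounded below, it exists for all $s>0$ \cite{ChC}, and
\[
\M(\omega_s^\chi)\le\M(\omega)+s\mathcal J_\chi(\omega)\qquad\text{for every }\omega\in\alpha .
\]
So the path is minimizing as $s\to0$. Global Calabi flows are minimizing by \cite{St}. This proves (1).

For (2), write $\chi'=\chi+dd^c\psi$. Up to a constant, $\mathcal J_{\chi'}-\mathcal J_\chi=\int\psi\,\omega^n$, which is bounded. So $\omega_{s_i}^{\chi'}$ minimizes $\K_i=\M+s_i\mathcal J_\chi$ up to an error $O(s_i)$. Apply Theorem \ref{general}.
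\end{proof}

\section{Further discussions}

\begin{prob}
Does Theorem \ref{main} hold for all sequences that minimize the Calabi energy, with no lower bound on $\M$? This would be the complete answer to the question of \cite{CS}, and we have not proved it. K-semistability does not imply a lower bound \cite[\S4]{TZ}. In such classes Corollary \ref{paths}(2) removes the dependence on $\chi$, but not the dependence on the sequence $s_i$. One seems to need a version of Proposition \ref{affine} localized to the non-collapsed part.
\end{prob}

\begin{prob}
Does some minimizing sequence always have an exhaustive limit? Theorem \ref{stab} shows, with no compactness assumption, that the functions $\kappa_{\eta(u_i)}$ form a Cauchy sequence modulo symplectomorphisms for each small $T$. What is missing is a regularity theory for the resulting object.
\end{prob}

\appendix
\section{Proof of Lemma \ref{var}}

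We use only Lemma \ref{LY}, \eqref{q} and \eqref{varDelta}. Write $q=q(t_0)$. Since $DR=\lambda^{-1}R(D\Delta)R$, the kernel $Dr$ is a linear combination of the kernels $Q_{ab}$ of
\[
R^a\dv B\nabla R^b,\qquad a+b=N+1 .
\]
Similarly $\L r$ is a combination of the kernels of
\begin{align}
&R^a\dv B\nabla R^b\dv B\nabla R^e,&&a+b+e=N+2,\label{double}\\
&R^a\dv(B'+B_c)\nabla R^b,&&a+b=N+1.\label{single}
\end{align}
All exponents lie between $1$ and $N$, and in each term one of them exceeds $m_0$. Transposition reverses their order. By duality, $R\dv$ is bounded on $L^1$.

\subsection{First derivatives}
Fix $y$. If $G=R(H+\dv\xi)$, then
\begin{equation}\label{agmon}
\int\frac{G^2+|\nabla G|^2}{r_y}\le C\int\frac{H^2+|\xi|^2}{r_y}.
\end{equation}
To see this, multiply $(\lambda-\Delta)G=\lambda(H+\dv\xi)$ by $G/r_y$ and integrate by parts. Since $|\nabla\log r_y|\le\sqrt{3\lambda}$, the cross term on the left is at most $\frac{\sqrt3}2\int(\lambda G^2+|\nabla G|^2)/r_y$, and can be absorbed.

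Let $m_0\le b\le N$ and $\xi=B\nabla r_b(\cdot,y)$. Then $|\xi|\le C|A|r_y$. Apply \eqref{agmon} $a$ times and integrate in $y$. By \eqref{q},
\[
\iint\frac{|Q_{ab}|^2+|\nabla Q_{ab}|^2}{r}\le C\iint|A(x)|^2r(x,y)\le Cq .
\]
By transposition, $\iint|Q_{ab}|^2/r\le Cq$ also when $a\ge m_0$. For any kernel, $[Q](x)^2\le\int|Q(x,y)|^2/r(x,y)\,dy$. If $a>m_0$, then $\nabla Q_{ab}=\nabla R\circ Q_{a-1,b}$, so Lemma \ref{LY} gives $\|[\nabla Q_{ab}]\|_2\le C\|[Q_{a-1,b}]\|_2$. Altogether, for $1\le a,b\le N$ with $\max(a,b)>m_0$,
\begin{equation}\label{first}
\iint\frac{|Q_{ab}|^2}r+\int[Q_{ab}]^2+\int[\nabla Q_{ab}]^2\le Cq .
\end{equation}
This proves the estimates for $Dr$.

\subsection{Second derivatives}
In \eqref{double} we may assume, after transposing, that $\max(b,e)>m_0$. The $L^1(X^2)$ norm of the kernel is then at most $C\int|A|\,[\nabla Q_{be}]\le Cq$, by \eqref{q} and \eqref{first}.

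In \eqref{single} we may assume that $b>m_0$. The term with $B'$ has norm at most $C\int|A|^2[\nabla r_b]\le Cq$.

It remains to treat $B_c$. Fix $y$ and put $\varrho=r_b(\cdot,y)$. By duality we must bound $\int c_{jk}G_{\bar j}\varrho_{\bar k}$, written in unitary frames, where $G=R^aH$ and $|H|\le1$. By Lemma \ref{LY},
\[
|\nabla G|+|\Delta G|+|\nabla\log\varrho|+|\Delta\log\varrho|\le C .
\]
Put $I=\int(c+|\nabla c|+|\Delta c|)\varrho$. Integrating by parts three times and using $G_{\bar jkj}=(\Delta G)_k$, we get
\[
\int c_{jk}G_{\bar j}\varrho_{\bar k}=\int c\,G_{\bar jk}\varrho_{\bar kj}
-\int\big(c_jG_{\bar j}\Delta\varrho+c_k\varrho_{\bar k}\Delta G+c\,\Delta G\,\Delta\varrho\big).
\]
The last integral is at most $CI$ in absolute value. For $\psi=G$ or $\psi=\log\varrho$, the Bochner formula with the weight $c\varrho\ge0$ gives
\begin{align*}
\int c\varrho\,|\nabla^2\psi|^2
&=\int\Big(\tfrac12\Delta(c\varrho)|\nabla\psi|^2+\Delta\psi\,\dv(c\varrho\nabla\psi)-c\varrho\Ric(\nabla\psi,\nabla\psi)\Big)\\
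&\le CI .
\end{align*}
Since $|\nabla^2\varrho|\le\varrho\,(|\nabla^2\log\varrho|+C)$, Cauchy--Schwarz bounds $|\int c\,G_{\bar jk}\varrho_{\bar kj}|$ by $CI$ as well. Finally, the integral of $I$ in $y$ is at most $Cq$, by \eqref{q}. This proves Lemma \ref{var}.\qed

\end{document}
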